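\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newcommand{\Lo}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{frontmatter}

\title{Description of regular Jordan domains for strongly elliptic equations by means of conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Jordan domains in which the Dirichlet problem for a second-order strongly elliptic equation with constant complex coefficients is solvable for all continuous data, and those in which the solution is unique. Both answers are metric conditions on a quasicircle attached to the domain and the equation. As an application, the von Koch snowflake is regular for every such equation.
\end{abstract}

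\begin{keyword}
Dirichlet problem\sep Strongly elliptic equations\sep Pseudoanalytic extension\sep Conformal welding\sep Chord-arc curves
\MSC[2020] 35J25\sep 30E25\sep 30C62
\end{keyword}

\end{frontmatter}

\section{Introduction}

In 1907 H.~Lebesgue \cite{Leb} proved that every continuous function on the boundary of a bounded simply connected plane domain has a harmonic extension to that domain. A linear change of variables transfers this theorem to all homogeneous second-order elliptic operators with constant real coefficients. Complex coefficients require different methods, since the maximum principle is lost. Let
$$
\Lo=c\,(\partial_y-\lambda_1\partial_x)(\partial_y-\lambda_2\partial_x),\qquad c\ne0,\quad \operatorname{Im}\lambda_1>0>\operatorname{Im}\lambda_2 .
$$
Such operators are called strongly elliptic. A bounded domain $\Omega$ is called $\Lo$-regular if the problem
\begin{equation*}
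\Lo u=0\ \text{ in }\Omega,\qquad u\in C(\overline\Omega),\qquad u|_{\partial\Omega}=\psi \tag{$\star$}
\end{equation*}
has a solution for every $\psi\in C(\partial\Omega)$.

The problem of describing $\Lo$-regular domains is closely tied to uniform approximation by polynomial solutions, which was studied by P.~V.~Paramonov and K.~Yu.~Fedorovskiy \cite{PF}. It is discussed as an open problem in the survey \cite{MPF} and by A.~O.~Bagapsh, K.~Yu.~Fedorovskiy and M.~Ya.~Mazalov \cite{BFM}. The closest earlier result is due to G.~C.~Verchota and A.~L.~Vogel \cite{VV}: domains with piecewise smooth boundary are regular. A.~O.~Bagapsh \cite{Bag} obtained series for the solutions in smooth domains, and he points out that solvability in a general Jordan domain is unknown. For the equation $\db^2u=0$, which is not strongly elliptic, M.~Ya.~Mazalov \cite{Maz} constructed a regular Jordan domain with nowhere analytic boundary.

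Here we give necessary and sufficient conditions, for all Jordan domains and all strongly elliptic $\Lo$, both for regularity and for uniqueness. The conditions concern the lengths of subsets of an auxiliary quasicircle $\Gamma$, which is obtained from $\Omega$ and $\Lo$ by solving one Beltrami equation. For the Laplacian, $\Gamma$ is always a circle. We also deduce a sufficient condition that involves only the shape of $\partial\Omega$ and covers fractal boundaries.

One step of our method comes from the work of T.~A.~Alexeeva and N.~A.~Shirokov \cite{AS} on H\"older classes on curves in $\mathbb R^3$, which builds on the pseudoanalytic extension of E.~M.~Dyn'kin \cite{Dyn}; see \cite{RS} for a recent development. In \cite{AS} a function is extended from a curve so that its defect in the equation is controlled near the curve, and is then recovered as the potential of that defect. Next the curve is subdivided dyadically, and the charge belonging to each piece is compensated by an auxiliary charge. We use the first step in Theorem~\ref{t4}, and part of the proof of Theorem~\ref{t1} resembles the second. In our problem the auxiliary charges must lie on the curve itself and must not change the boundary values. Some pieces of the curve cannot carry such charges, and the criterion says exactly when the other pieces can make up for them.

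Several other ideas are borrowed. The removal of a shift from a boundary value problem by conformal welding is classical \cite{Lit}. The jump problem on nonrectifiable curves was solved for H\"older data by B.~A.~Kats \cite{Kats}. It is known from the work of A.~Browder and J.~Wermer \cite{BW} and from \cite{BCGJ} that a curve without tangents admits many continuous functions analytic off it. Nonconstant functions with zero derivative on an arc were found by H.~Whitney \cite{Wh35}. Their relation to non-$\sigma$-finite length is also known, see \cite{SS,Nor,AGPP}. Theorem~\ref{t5} below is a quantitative statement of this kind, proved in the form that we need.

Section~2 begins with the construction of $\Gamma$ and the statements. The auxiliary Theorems~\ref{t4} and~\ref{t5} are proved in Sections~2.1 and~2.2. Section~2.3 is devoted to the criterion of regularity, Theorem~\ref{t1}. Theorems~\ref{t2} and~\ref{t3} are proved in Sections~2.4 and~2.5, and Section~2.6 contains an example.

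\section{Main results}

Taking $x+\lambda_1y$ as the new complex variable $z$ and dropping a constant factor, we may assume that
$$
\Lo=\db(\partial-\tau\db),\qquad |\tau|<1 .
$$
Here $\tau=0$ exactly when the original operator is a multiple of one with real coefficients. Put $Tz=\bar z+\tau z$.

Let $\Omega$ be a bounded Jordan domain and let $\varphi:\overline\Omega\to\overline\D$ be a Riemann map. The map $\xi\mapsto T\varphi^{-1}(1/\bar\xi)$ is quasiconformal in $|\xi|>1$, and its Beltrami coefficient $\mu$ has modulus $|\tau|$. Set $\mu=0$ in $\D$. Let $\Phi$ be a quasiconformal homeomorphism of $\C$ with coefficient $\mu$, and put $\Phi(\infty)=\infty$. We call
$$
\Gamma=\Phi(\partial\D)
$$
the \emph{characteristic curve} of the pair $(\Omega,\Lo)$. Any choice of $\varphi$ and $\Phi$ may be used below. Let $D_+$ and $D_-\ni\infty$ be the complementary domains of $\Gamma$, and put
$$
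p(z)=\Phi(\varphi(z)),\qquad q(z)=\Phi\bigl(1/\overline{\varphi(z)}\bigr),\qquad R=q\circ p^{-1}.
$$
Then $p:\Omega\to D_+$ and $q\circ T^{-1}:T\Omega\to D_-$ are conformal, and $p=q$ on $\partial\Omega$. Thus $\Gamma$ is the result of welding $\Omega$ to $T\Omega$ along $T$.

We write $|E|$ for the diameter of a set $E$, $\ell(E)$ for its length (one-dimensional Hausdorff measure), and $d(w)=\dist(w,\Gamma)$. The letter $C$ stands for constants depending only on $\Omega$, $\Lo$ and $\Gamma$, unless it occurs in an estimate of a given function. An \emph{arc} is a positively oriented closed subarc $I=[a,b]$ of $\Gamma$ with $0<|I|\le|\Gamma|/2$. Since $\Gamma$ is a quasicircle, it has the following standard properties \cite{AIM,GH}.

\begin{itemize}
\item[(Q1)] $|I|\le C_0|b-a|$ for every arc $I=[a,b]$.
\item[(Q2)] Two finite points $w_1,w_2$ of $\overline D_+$ (of $\overline D_-$) can be joined through $D_+$ (through $D_-$) by a path of length at most $C|w_1-w_2|$. On this path $Cd(w)$ is not less than the length of the shorter of the two parts into which $w$ divides it.
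\item[(Q3)] The set $\{d<\delta\}$ has area $O(\delta^\alpha)$ as $\delta\to0$, for some $\alpha>0$.
\item[(Q4)] $|Rw-w|\le Cd(w)$ and $d(Rw)\asymp d(w)$ for $w\in D_+$ close to $\Gamma$.
\end{itemize}

A compact set $K\subset I$ \emph{spans} the arc $I$ if it contains both endpoints of $I$. The components of $I\setminus K$ are then called gaps, and $\gap(I,K)$ denotes the sum of their diameters. Projecting onto a line, we see that
\begin{equation}\label{proj}
|I|\le \ell(K)+\gap(I,K).
\end{equation}
Our main result is the following criterion.

\begin{thm}\label{t1}
Let $\Lo$ be strongly elliptic, let $\Omega$ be a bounded Jordan domain, and let $\Gamma$ be their characteristic curve. The following statements are equivalent.
\begin{itemize}
\item[(a)] $\Omega$ is $\Lo$-regular.
\item[(b)] There is a constant $C_*\ge1$ such that
\begin{equation}\label{crit}
\ell(K)\le C_*\bigl(|I|+\gap(I,K)\bigr)
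\end{equation}
for every arc $I$ and every compact set $K$ of finite length spanning $I$.
\item[(c)] The same holds for all compact spanning sets of $\sigma$-finite length.
\end{itemize}
\end{thm}

Condition (b) can hold for two opposite reasons. It holds if $\Gamma$ is a chord-arc curve, that is, if $\ell(I)\le C|I|$ for all arcs. It also holds if $\Gamma$ is so rough that $\gap(I,K)=\infty$ whenever $0<\ell(K)<\infty$. Uniqueness separates these two cases.

\begin{thm}\label{t2}
Under the same assumptions, problem $(\star)$ with $\psi=0$ has only the zero solution if and only if $\Gamma$ has $\sigma$-finite length. Problem $(\star)$ has exactly one solution for every $\psi\in C(\partial\Omega)$ if and only if $\Gamma$ is a chord-arc curve.
\end{thm}

Call $z_0\in\partial\Omega$ a \emph{flat point} if, as $r\to0$, the set $\partial\Omega\cap\{|z-z_0|\le r\}$ lies within distance $o(r)$ of a straight line, which may depend on $r$. This notion is invariant under linear changes of variables.

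\begin{thm}\label{t3}
Suppose that $\partial\Omega$ is a quasicircle with at most countably many flat points. Then $\Omega$ is $\Lo$-regular for every strongly elliptic $\Lo$. The solutions are unique only if $\tau=0$.
\end{thm}

The von Koch snowflake satisfies this assumption, since every small disc centered on it contains a copy of the Koch arc of comparable size.

The proofs rest on a description of the solutions with given data. Let $\Lambda$ be a complex function of arcs that is additive under subdivision. We extend it by additivity to longer subarcs and to $\Gamma$ itself. We call $\Lambda$ a \emph{primitive} of $h\in C(\Gamma)$ if
\begin{equation}\label{prim}
\Lambda(I)=h(a)(b-a)+o(|I|),\qquad I=[a,b],
\end{equation}
uniformly as $|I|\to0$. Primitives of the zero function are called \emph{null}.

\begin{thm}\label{t4}
There is a linear bijection $u\mapsto\Lambda_u$ from the space of all $u\in C(\overline\Omega)$ with $\Lo u=0$ in $\Omega$ onto the space of all primitives. Here $\Lambda_u$ is a primitive of $u\circ p^{-1}|_\Gamma$. The restriction to $\Gamma$ of any function from $C^\infty(\C)$ has a primitive.
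\end{thm}

Null primitives will serve as the compensating charges. The next theorem supplies them.

\begin{thm}\label{t5}
Let $\mathcal K$ be the class of compact sets of $\sigma$-finite length. If condition {\rm(b)} holds, $\mathcal K$ may instead be the class of compact sets of finite length. For an arc $I$ put
$$
\beta(I)=\inf\{\gap(I,K):\ K\in\mathcal K,\ K\text{ spans }I\}.
$$
Then there is a nonnegative measure $\Theta$ on $I$ which is a null primitive and satisfies $\Theta(I)\ge\beta(I)/2$ and $\Theta(J)\le|J|$ for all arcs $J\subset I$.
\end{thm}

\subsection{Proof of Theorem~\ref{t4}}

If $\Lo u=0$, then $(\partial-\tau\db)u$ is holomorphic. Subtracting its antiderivative from $u$, we obtain a function annihilated by $\partial-\tau\db$, that is, a holomorphic function of $Tz$. Hence the solutions in $\Omega$ are exactly the functions
\begin{equation}\label{rep}
u=f\circ p-g\circ q,
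\end{equation}
where $f$ is holomorphic in $D_+$ and $g$ is holomorphic in $D_-$, including $\infty$. The pair $(f,g)$ is determined up to a common additive constant. The function $u$ solves $(\star)$ with $\psi=h\circ p$ if and only if
\begin{equation}\label{jump}
f(w)-g(Rw)\to h(\zeta)\quad\text{as } w\to\zeta\in\Gamma,\ w\in D_+ .
\end{equation}

\emph{Construction of $\Lambda_u$.} Let $u\in C(\overline\Omega)$ be a solution. Interior estimates give $\dist(z,\partial\Omega)|\nabla u(z)|\to0$ as $z\to\partial\Omega$. We have
$$
(\partial-\tau\db)u=(f\circ p)',\qquad \db u(z)=-(g\circ q\circ T^{-1})'(Tz).
$$
We apply Koebe's $1/4$-theorem to $p^{-1}$ and to $T\circ q^{-1}$ in the disc with center $w$ and radius $d(w)$. It shows that $d(w)|f'(w)|$ and $d(w)|g'(w)|$ tend to zero as $w\to\Gamma$ in $D_+$ and $D_-$, respectively.

Let $w_1,w_2\in D_+$ be such that $d(w_1)$, $d(w_2)$ and $|w_1-w_2|$ are at most $Cr$. Integrating $f'$ along the path from (Q2), we get, uniformly as $r\to0$,
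\begin{equation}\label{bloch}
|f(w_1)-f(w_2)|\le o(1)\Bigl(1+\Bigl|\log\frac r{d(w_1)}\Bigr|+\Bigl|\log\frac r{d(w_2)}\Bigr|\Bigr).
\end{equation}
The same is true of $g$ in $D_-$. The same integration shows that $f$ and $g$ are $O(\log(1/d))$ near $\Gamma$.

Fix $w_*\in D_+$, and let $F$ and $G$ be antiderivatives of $f$ and $g$. The function $G$ is single-valued apart from a term $c\log(w-w_*)$. By (Q2), $F$ and the local branches of $G$ have modulus of continuity $O(t\log(1/t))$ near $\Gamma$, so they extend continuously to $\Gamma$. We define $\Lambda_u(I)$ as the increment of $F-G$ along $I$.

Let $I=[a,b]$ be a small arc and put $r=|b-a|$. Join $a$ to $b$ by paths $\gamma_\pm$ in $D_\pm$ as in (Q2), and let $w_I$ be the midpoint of $\gamma_+$. Then $d(w_I)\asymp r$. By \eqref{bloch}, (Q4) and the integrability of the logarithm,
$$
\Lambda_u(I)=\int_{\gamma_+}f\,dw-\int_{\gamma_-}g\,dw=\bigl(f(w_I)-g(Rw_I)\bigr)(b-a)+o(r).
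$$
Together with \eqref{jump}, this gives \eqref{prim}.

\emph{Injectivity.} If $\Lambda_u=0$, then $c=0$, and we may assume that $F=G$ on $\Gamma$. The two functions then form one function $W$ on $\C$, holomorphic off $\Gamma$, with local modulus of continuity $O(t\log(1/t))$. Let $W_\delta$ be its mollification at scale $\delta$. The function $\db W_\delta$ is supported in $\{d\le\delta\}$ and is $O(\log(1/\delta))$. By (Q3) it tends to zero in $L^1$, so $W$ is entire. Its derivative is bounded at infinity, hence constant. Therefore $f$ and $g$ equal the same constant, and $u=0$.

\emph{Surjectivity.} Let $\Lambda$ be a primitive of $h$. The pair $f=0$, $g=1/(w-w_*)$ gives a continuous solution with $\Lambda_u(\Gamma)=-2\pi i$. Subtracting a multiple of this primitive, we may assume that $\Lambda(\Gamma)=0$. Then $\Lambda([a,b])=\Psi(b)-\Psi(a)$ for a function $\Psi$ on $\Gamma$. By \eqref{prim} and (Q1),
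$$
\Psi(b)-\Psi(a)=h(a)(b-a)+o(|b-a|),\qquad a,b\in\Gamma,
$$
uniformly. By Whitney's $C^1$ extension theorem \cite{Wh34}, $\Psi$ has a pseudoanalytic extension: it extends to a compactly supported function $\Psi\in C^1(\C)$ with $\partial\Psi=h$ and $\db\Psi=0$ on $\Gamma$. Consequently the function $m$, equal to $\db\Psi$ in $D_+$ and to zero elsewhere, is \emph{continuous} on $\C$. Let
\begin{equation}\label{pot}
V(w)=\frac1\pi\int\frac{m(y)}{w-y}\,dA(y),
\end{equation}
where $dA$ is area measure, so that $\db V=m$.

We claim that on every disc $B$ of radius $r$ the potential $V$ differs from some real-affine function by $o(r)$, uniformly as $r\to0$. Write $m=m_1+m_2$, where $m_1$ is smooth, $|m_2|\le\varepsilon$, and both have compact support. The potential of $m_1$ is affine on $B$ up to $O(r^2)$. The part of $m_2$ lying in $2B$ has potential $O(\varepsilon r)$. The remaining part has a potential that is holomorphic in $B$, with second derivative $O(\varepsilon/r)$ there. The claim follows.

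The functions $F=\Psi-V$ and $G=-V$ are holomorphic in $D_+$ and $D_-$, respectively. Put $f=F'$ and $g=G'$. Let $w\in D_+$ be close to $\Gamma$, let $r=d(w)$, and let $\zeta$ be a nearest point of $\Gamma$. By (Q4), a disc with center $\zeta$ and radius $Cr$ contains the circles $|y-w|=r/2$ and $|y-Rw|=d(Rw)/2$. In that disc
$$
\Psi(y)=\Psi(\zeta)+h(\zeta)(y-\zeta)+o(r),\qquad V(y)=a_0+a_1y+a_2\bar y+o(r).
$$
Cauchy's formula for the derivative on the two circles gives
$$
f(w)=h(\zeta)-a_1+o(1),\qquad g(Rw)=-a_1+o(1).
$$
The coefficient $a_1$ may be large, but it cancels in the difference, and \eqref{jump} holds. Since $F-G=\Psi$ on $\Gamma$, the solution \eqref{rep} satisfies $\Lambda_u=\Lambda$.

Finally, let $H\in C^\infty(\C)$. Define $V$ by \eqref{pot} with $m=\db H$ in $D_+$ and $m=0$ elsewhere. Then $V$ is continuous, and the pair $f=H-V$, $g=-V$ satisfies \eqref{jump} with $h=H|_\Gamma$. So $H|_\Gamma$ has a primitive. Theorem~\ref{t4} is proved.

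\subsection{Proof of Theorem~\ref{t5}}

We may assume that $\beta=\beta(I)>0$. We shall choose numbers $\delta_1>\delta_2>\dots$ tending to zero. Put $\varepsilon_n(r)=2^{-k}$, where $k$ is the number of indices $j\le n$ with $r\le\delta_j$. The function $r\varepsilon_n(r)$ is nondecreasing and lower semicontinuous. Let
$$
B_n=\inf\sum_J|J|\,\varepsilon_n(|J|),
$$
where the infimum is taken over all $K\in\mathcal K$ spanning $I$, and $J$ runs over the gaps of $K$. Thus $B_0=\beta$ and $B_n\le\beta$. We claim that, once $\delta_1,\dots,\delta_n$ are fixed,
\begin{equation}\label{Bn}
B_{n+1}\to B_n\quad\text{as }\delta_{n+1}\to0 .
\end{equation}

Clearly $B_{n+1}\le B_n$. If \eqref{Bn} fails, there are a number $b<B_n$, values $\delta^{(j)}\to0$ of $\delta_{n+1}$, and sets $K_j\in\mathcal K$ for which the corresponding sums are at most $b$. Then
$$
\gap(I,K_j)\le b':=2^{n+1}\beta .
$$
List the gaps $J_{j1},J_{j2},\dots$ of $K_j$ in order of nonincreasing diameter, adding empty sets if necessary. Then $|J_{ji}|\le b'/i$. Passing to a subsequence, we may assume that for each $i$ the gaps $J_{ji}$ converge, in the sense of endpoints, to an open arc $J_i$, possibly empty. These arcs are disjoint, and the nonempty ones are the gaps of the compact set $K=I\setminus\bigcup J_i$. If $J_i\neq\varnothing$, then $|J_{ji}|>\delta^{(j)}$ for large $j$. By Fatou's lemma,
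\begin{equation}\label{fatou}
\sum_i|J_i|\,\varepsilon_n(|J_i|)\le b<B_n .
\end{equation}

To reach a contradiction we check that $K\in\mathcal K$. Fix $m$. The set $K\setminus K_j$ is covered by the gaps $J_{ji}$ with $i>m$ and by the sets $J_{ji}\setminus J_i$ with $i\le m$. The latter consist of at most $2m$ subarcs whose diameters tend to zero as $j\to\infty$. So for large $j$ the set $K\setminus K_j$ is covered by sets of diameter at most $b'/m$, with sum of diameters at most $b'+1$.

Since $m$ is arbitrary, $\ell(K\setminus\bigcup_jK_j)\le b'+1$, and $K$ has $\sigma$-finite length. If (b) holds and all $K_j$ have finite length, then $\ell(K_j)\le C_*(|I|+b')$. The same coverings then give $\ell(K)\le C_*(|I|+b')+b'+1$. In both cases $K\in\mathcal K$, which contradicts \eqref{fatou}. This proves \eqref{Bn}.

By \eqref{Bn} we can choose the $\delta_n$ so that $B_n\ge\beta/2$ for all $n$. The function $\varepsilon=\lim\varepsilon_n$ is nondecreasing, $\varepsilon\le1$, and $\varepsilon(r)\to0$ as $r\to0$. Let $I=[a,b]$. Put $\theta(a)=0$ and
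$$
\theta(x)=\inf\sum_J|J|\,\varepsilon(|J|),\qquad x\in I\setminus\{a\},
$$
the infimum being taken over finite subdivisions of $[a,x]$ into arcs $J$. Truncating or prolonging a subdivision, we find that
$$
0\le\theta(y)-\theta(x)\le|J|\,\varepsilon(|J|)\qquad\text{for }J=[x,y]\subset I .
$$
For a fixed finite subdivision of $I$, we have $\varepsilon=\varepsilon_n$ on all its diameters when $n$ is large. Finite sets belong to $\mathcal K$, so $\theta(b)\ge\beta/2$. The measure $\Theta=d\theta$ has the required properties.

\subsection{Proof of Theorem~\ref{t1}}

Primitives form a Banach space with the norm $\|\Lambda\|=\sup_I|\Lambda(I)|/|I|$. By (Q1), the map that sends a primitive of $h$ to $h$ is bounded from this space to $C(\Gamma)$. By Theorem~\ref{t4}, statement (a) means that this map is onto. The implication (c)$\Rightarrow$(b) is obvious.

We shall use the following observation, which is immediate from the definition of length.

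\begin{itemize}
\item[(S)] Let $E$ have $\sigma$-finite length, and let $\phi:E\to\mathbb R$ satisfy $|\phi(x)-\phi(y)|=o(|x-y|)$ uniformly. Then $\phi(E)$ has Lebesgue measure zero.
\end{itemize}

\emph{Proof of }(a)$\Rightarrow$(c). By the open mapping theorem, every $h$ with $|h|\le1$ has a primitive with $\|\Lambda\|\le C_1$. Let a set $K$ of $\sigma$-finite length span $I$. Take points $x_0,\dots,x_n$ of $K$ in their order on $I$, with $I=[x_0,x_n]$. Put $I_i=[x_{i-1},x_i]$, and choose constants $h_i$ with
$$
h_i(x_i-x_{i-1})=|x_i-x_{i-1}| .
$$
Given $\delta>0$, take $h\in C(\Gamma)$ with $|h|\le1$ which equals $h_i$ on $I_i$ outside two end arcs of diameter at most $\delta$. Let $\Lambda$ be a primitive of $h$ with $\|\Lambda\|\le C_1$, and put
$$
\phi_i(x)=\operatorname{Re}\bigl(\Lambda([x_{i-1},x])-h_i(x-x_{i-1})\bigr),\qquad x\in I_i .
$$
The oscillation of $\phi_i$ on any subarc $J$ is at most $(C_1+1)|J|$. By (S) and (Q1), $\phi_i$ maps the part of $K\cap I_i$ outside the end arcs to a set of measure zero. Since $\phi_i(I_i)$ is an interval containing $\phi_i(x_{i-1})=0$, we obtain
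$$
\bigl|\operatorname{Re}\Lambda(I_i)-|x_i-x_{i-1}|\bigr|=|\phi_i(x_i)|\le(C_1+1)\bigl(\gap(I_i,K\cap I_i)+2\delta\bigr).
$$
We sum over $i$, use $|\Lambda(I)|\le C_1|I|$, and let $\delta\to0$. This gives
\begin{equation}\label{poly}
\sum_i|x_i-x_{i-1}|\le C_1|I|+(C_1+1)\gap(I,K).
\end{equation}

Now subdivide $I$ into arcs of diameter at most $\rho$, and replace each division point lying in a gap by the two endpoints of that gap. We obtain points $x_i\in K$ such that each $I_i$ either has diameter at most $\rho$ or is the closure of a gap. Arcs of the first kind cover $K$ up to a finite set. By (Q1), the sum of their diameters is at most $C_0$ times the right-hand side of \eqref{poly}. Letting $\rho\to0$, we get (c).

\emph{Proof of }(b)$\Rightarrow$(a). It is enough to show that every smooth $h$ with $|h|\le1$ on $\Gamma$ has a primitive with
\begin{equation}\label{goal}
\|\Lambda\|\le C,
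\end{equation}
where $C$ does not depend on $h$. Indeed, any continuous function is the sum of a series of smooth ones with summable maximum norms, and the series of their primitives then converges.

We first construct a dyadic subdivision of $\Gamma$. An arc of diameter at least $r$ can be divided into arcs with diameters in $[r,2r]$: we cut off successive arcs of diameter $r$ and attach the remainder to the last one. Put $r_k=2^{-k-2}|\Gamma|$. Starting with $\Gamma$, we obtain nested subdivisions in which the arcs of generation $k\ge0$ have diameters in $[r_k,2r_k]$. By (Q1), the initial points of the children of an arc of generation $k$ are at least $r_{k+1}/C_0$ apart. So the number of children is bounded by a constant.

By Theorem~\ref{t4}, $h$ has a primitive $\Lambda_0$, whose norm we do not control. By \eqref{prim}, we can fix $n$ so large that
\begin{equation}\label{small}
|\Lambda_0(J)|\le2|J|\qquad\text{whenever }|J|\le2r_n .
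\end{equation}
We call the arcs of generations $0,\dots,n$ \emph{nodes}, and those of generation $n$ \emph{leaves}. Put
$$
\eta=\frac1{4C_*},\qquad M=8C_* ,
$$
and define $\beta$ by means of sets of finite length. A leaf $I$ is \emph{poor} if $\beta(I)<\eta|I|$, and \emph{rich} otherwise. We shall change $\Lambda_0$ only on the rich leaves.

Suppose that a node $S$ is subdivided into two families of nodes, $\mathcal P$ and $\mathcal F$, where $\mathcal P$ consists of poor leaves. We claim that
\begin{equation}\label{key}
\sum_{I\in\mathcal P}|\Lambda_0(I)|\le M\Bigl(|S|+\sum_{J\in\mathcal F}|J|\Bigr).
\end{equation}
Each $I\in\mathcal P$ is spanned by a set $K_I$ of finite length with $\gap(I,K_I)<\eta|I|$. By \eqref{proj}, $\ell(K_I)\ge|I|/2$. Apply \eqref{crit} to $S$ and to the union of the sets $K_I$ and the endpoints of the arcs of $\mathcal F$. We get
$$
\frac12\sum_{I\in\mathcal P}|I|\le C_*\Bigl(|S|+\sum_{J\in\mathcal F}|J|+\eta\sum_{I\in\mathcal P}|I|\Bigr).
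$$
Since $C_*\eta=1/4$, the last term is absorbed by the left-hand side, and \eqref{key} follows from \eqref{small}.

Next we look for real numbers $t_S$, indexed by the nodes, with three properties:
\begin{itemize}
\item[(i)] $t_S$ is the sum of the numbers assigned to the children of $S$, if $S$ is not a leaf;
\item[(ii)] $|t_S|\le M|S|$;
\item[(iii)] $t_I=\operatorname{Re}\Lambda_0(I)$ for every poor leaf $I$.
\end{itemize}
Put $X_I=\{\operatorname{Re}\Lambda_0(I)\}$ for a poor leaf and $X_I=[-M|I|,M|I|]$ for a rich one. For the other nodes put, recursively,
$$
Y_S=\sum_{S'\text{ a child of }S}X_{S'},\qquad X_S=Y_S\cap[-M|S|,M|S|].
$$
We show by induction that $X_S$ is a nonempty closed interval whose left and right endpoints have the form
\begin{equation}\label{ends}
\sum_{I\in\mathcal P}\operatorname{Re}\Lambda_0(I)-M\sum_{J\in\mathcal F}|J|,\qquad
\sum_{I\in\mathcal P'}\operatorname{Re}\Lambda_0(I)+M\sum_{J\in\mathcal F'}|J| .
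\end{equation}
Here $(\mathcal P,\mathcal F)$ and $(\mathcal P',\mathcal F')$ are subdivisions of $S$ of the kind considered in \eqref{key}.

This is clear for leaves. If it holds for the children of $S$, then the endpoints of $Y_S$ have the form \eqref{ends}. By \eqref{key}, the left one is at most $M|S|$ and the right one is at least $-M|S|$. Hence $X_S\ne\varnothing$. An endpoint of $X_S$ is either the corresponding endpoint of $Y_S$ or the number $\mp M|S|$, which comes from the trivial subdivision $\{S\}$. The induction is complete.

Choosing $t_S\in X_S$ successively, from generation $0$ downwards, we obtain (i)--(iii). We do the same for $\operatorname{Im}\Lambda_0$ and combine the results. This gives complex numbers $t_S$ satisfying (i), with $|t_S|\le2M|S|$, and with $t_I=\Lambda_0(I)$ on the poor leaves.

For a rich leaf $I$, Theorem~\ref{t5} gives a measure $\Theta_I$ with $\Theta_I(I)\ge\eta|I|/2$. We now add the compensating charges:
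\begin{equation}\label{comp}
\Lambda=\Lambda_0+\sum_{I\text{ rich}}\frac{t_I-\Lambda_0(I)}{\Theta_I(I)}\,\Theta_I .
\end{equation}
The sum is finite and its terms are null, so $\Lambda$ is again a primitive of $h$. We have $\Lambda(S)=t_S$ for every node $S$. The coefficients in \eqref{comp} do not exceed $4(M+1)/\eta$ in modulus. Together with \eqref{small}, this gives $|\Lambda(J)|\le C|J|$ whenever $J$ is a node or a subarc of a leaf.

An arbitrary arc $J$ is made up of at most two subarcs of leaves and of the maximal nodes contained in $J$. The parent of a maximal node, if it has one, contains an endpoint of $J$. So each generation $k$ contributes a bounded number of maximal nodes, and only generations with $r_k\le|J|$ contribute. Summing the geometric series, we obtain $|\Lambda(J)|\le C|J|$. None of the constants depends on $n$ or $h$. Thus \eqref{goal} holds, and Theorem~\ref{t1} is proved.

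\subsection{Proof of Theorem~\ref{t2}}

By Theorem~\ref{t4}, uniqueness means that every null primitive is zero. Suppose that $\Gamma$ has $\sigma$-finite length, and let $\Lambda$ be null. On an arc $[a,b]$, the real and imaginary parts of $x\mapsto\Lambda([a,x])$ are continuous. By (S) their ranges have measure zero, so they are constant. Hence $\Lambda=0$.

Conversely, suppose that some arc $I$ does not have $\sigma$-finite length. Define $\beta$ by means of sets of $\sigma$-finite length. If $\beta(I)=0$, there are such sets $K_j$ with $\gap(I,K_j)\to0$. Then $\ell(I\setminus\bigcup K_j)=0$, contrary to the choice of $I$. So $\beta(I)>0$, and Theorem~\ref{t5} gives a nonzero null primitive.

A chord-arc curve has finite length and satisfies (b), so for such $\Gamma$ we have both existence and uniqueness. Conversely, if both hold, then $\Gamma$ has $\sigma$-finite length, and (c) applies to $K=I$. It gives $\ell(I)\le C_*|I|$ for all arcs. Theorem~\ref{t2} is proved.

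\subsection{Proof of Theorem~\ref{t3}}

If $\tau=0$, then $\Gamma$ is a circle and Theorem~\ref{t2} applies. Let $\tau\ne0$. We say that $\Gamma$ has a tangent at $w_0$ if $(w-w_0)/|w-w_0|$ has opposite limits as $w\to w_0$ along $\Gamma$ from the two sides. We first prove the following statement.

\begin{itemize}
\item[(T)] If $\tau\neq0$, $\partial\Omega$ is a quasicircle, and $\Gamma$ has a tangent at $p(z_0)$, then $z_0$ is a flat point.
\end{itemize}

We may assume that $z_0=0$, $p(z_0)=0$, and the tangent is the real axis, with $D_+$ above it. The maps $P_+=p^{-1}$ and $P_-=T\circ q^{-1}$ are conformal maps between quasidiscs. They therefore extend quasiconformally to the sphere and are quasisymmetric near $0$. On $\Gamma$ we have
\begin{equation}\label{weld}
P_-=\overline{P_+}+\tau P_+ .
\end{equation}

Let $r_n\to0$. Choose $w_n\in\Gamma$ with $|P_+(w_n)|=r_n$, and put $\rho_n=|w_n|$. By \eqref{weld}, $|P_-(w_n)|\asymp r_n$. Along a subsequence, the maps $P_\pm(\rho_nw)/r_n$ converge locally uniformly to quasisymmetric homeomorphisms $U_\pm$ of $\C$. Such maps have at most polynomial growth. The curves $\Gamma/\rho_n$ converge to $\mathbb R$. So $U_+$ is holomorphic in the upper half-plane, $U_-$ is holomorphic in the lower one, and they satisfy \eqref{weld} on $\mathbb R$.

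Consider the function equal to $\tau U_+(w)$ for $\operatorname{Im}w\ge0$ and to $U_-(w)-\overline{U_+(\bar w)}$ for $\operatorname{Im}w\le0$. It is continuous, hence entire, hence a polynomial. Since $\tau\ne0$, the map $U_+$ coincides in the closed upper half-plane with a polynomial of some degree $k\ge1$. If $k\ge2$, then as $t\to+\infty$
$$
|U_+(t)-U_+(te^{2\pi i/k})|=O(t^{k-1}),\qquad |U_+(t)-U_+(0)|\asymp t^k ,
$$
which contradicts quasisymmetry. So $k=1$, and the curves $\partial\Omega/r_n$ converge locally to the straight line $U_+(\mathbb R)$. The sequence $r_n$ was arbitrary, and (T) follows.

Under the assumptions of the theorem, $\Gamma$ thus has a tangent at no more than countably many points. Let $K$ span an arc $I$, with $\ell(K)<\infty$ and $\gap(I,K)<\infty$. We claim that $\ell(K)=0$.

Replace every gap by its chord. By \eqref{proj}, applied to subarcs with endpoints in $K$, the resulting path $\gamma$ has length at most $\ell(K)+\gap(I,K)$. Parametrize $\gamma$ by arc length, and let $K'$ be the set of parameters corresponding to $K$. If $\ell(K)>0$, then $K'$ has positive measure. Almost every $s_0\in K'$ is a density point of $K'$ at which $\gamma'$ exists and has modulus one. A chord at parameter distance $t$ from such a point has length $o(t)$. By (Q1), the corresponding gap has diameter $o(t)$. Therefore $\Gamma$ has a tangent at $\gamma(s_0)$. This yields uncountably many points with a tangent, and the contradiction proves the claim.

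Hence (b) holds, and $\Omega$ is $\Lo$-regular. If the solutions were unique, $\Gamma$ would be a chord-arc curve by Theorem~\ref{t2}, and would have tangents almost everywhere. This is impossible. Theorem~\ref{t3} is proved.

\subsection{An example}

We finally check that condition (b) is not automatic when $\tau\neq0$. In the construction of the snowflake, each segment is replaced by four segments. Start with one side of the initial triangle. Perform this replacement on it, then on the first of the four new segments, then on the first of the next four, and so on. Let $S_j$ be the second segment produced at step $j$. For $\nu=(\nu_j)$ in the compact space $\{0,1,\dots,\infty\}^{\mathbb N}$, perform $\nu_j$ further generations of the Koch construction on each $S_j$. The resulting curve $\partial\Omega_\nu$ satisfies the three-point condition, as the snowflake does, and so is a quasicircle.

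The natural parametrization of $\partial\Omega_\nu$ depends continuously on $\nu$ in the uniform norm. By Rad\'o's theorem \cite[Theorem~2.11]{Pom}, so does the Riemann map $\varphi_\nu^{-1}:\overline\D\to\overline\Omega_\nu$, normalized at the center of the triangle. The coefficients $\mu_\nu$ have modulus at most $|\tau|$ and depend continuously on $\nu$ almost everywhere. Hence the maps $\Phi_\nu$, normalized to fix $0$ and $1$, depend continuously on $\nu$ as well \cite{AIM}. It follows that the length $\ell_j(\nu)$ of the part of $\Gamma_\nu$ corresponding to $S_j$ is lower semicontinuous in $\nu$.

By (T), $\ell_j(\nu)=\infty$ whenever $\nu_j=\infty$. By compactness, there is a finite $N_j$ such that $\ell_j(\nu)>1$ whenever $\nu_j\ge N_j$. Take $\nu=(N_j)$. Then $\Gamma_\nu$ has infinite length.

On the other hand, $\partial\Omega_\nu$ consists of countably many segments and one further point. On each segment $T$ coincides with a map $Az=az+b$. Since $T$ reverses orientation, $A$ takes the outer side of the segment into $T\Omega_\nu$. So $q\circ T^{-1}\circ A$ continues $p$ holomorphically across the interior of the segment. Therefore $\Gamma_\nu$ has $\sigma$-finite length. A subarc of infinite length, taken as both $I$ and $K$, violates (c), and hence (b) fails too.

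\end{document}
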